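\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fc}{\mathfrak c}
\newcommand{\m}{\mathfrak m}
\newcommand{\hol}{\mathfrak{hol}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\ad}{\operatorname{ad}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{crl}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\title[Holonomy of $tt^*$-geometry]{Holonomy of $tt^*$-geometry and the Kazama--Suzuki singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

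\begin{document}

\begin{abstract}
Let $f$ be a quasi-homogeneous polynomial with an isolated singularity and Milnor number $\mu$. The ground states of the Schr\"odinger operators of $f-\sum t_ix_i$ form a $tt^*$-bundle. We classify its holonomy, for any weights and any number of variables. If $f$ is not a Thom--Sebastiani sum, the holonomy algebra is $\fsl_\mu$, $\fsp_\mu$ or $\fso_\mu$, unless the Jacobian algebra of $f$ is the cohomology ring of
\begin{itemize}
\item a Grassmannian,
\item a spinor variety,
\item the Cayley plane or the Freudenthal variety.
\end{itemize}
All these exceptions occur. They are the potentials of the Kazama--Suzuki coset models, which thus take the place of the symmetric spaces in Berger's theorem. The same classification holds for the Galois group of the period matrix.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Vacuum bundles and coset models: the question from physics}

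Cecotti and Vafa \cite{CV} found that the vacua of a family of Landau--Ginzburg models form a Hermitian bundle whose curvature is given by the chiral ring. This is $tt^*$-geometry, a generalization of variations of Hodge structure. A basic question about any such geometry is how far its structure group can be reduced.

Three sources of reduction are known. A sum of potentials in separate variables gives a tensor product. An odd potential gives a bilinear form. The third source is not visible in the potential. Lerche, Vafa and Warner \cite{LVW} showed that certain Kazama--Suzuki coset models \cite{KS} have Landau--Ginzburg potentials whose chiral rings are the cohomology rings of Hermitian symmetric spaces. After a suitable deformation, the vacua of these models are the weights of a representation and the solitons are roots \cite{LW,EWY}.

\begin{prob}
Does any other quasi-homogeneous potential have a reduced structure group?
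\end{prob}

\subsection{Progress in mathematics}

Hertling \cite{He} constructed $tt^*$-structures for singularities from oscillating integrals. Fan \cite{F} constructed them from the Schr\"odinger operator itself, and asked for a study of the resulting period mappings. The analytic theory was developed further in \cite{T,LiW}.

In one variable, Katz \cite{Ka} computed the differential Galois groups of the generalized Airy equations. Up to scalars they are $SL$ or $Sp$. Kamgarpour and Sage \cite{KaS} computed the groups of Airy connections on the line for all simple structure groups. These results start from an ordinary differential equation. They do not say which singularities in several variables can have a small group.

\subsection{The classification}

Let $S=\C[x_1,\dots,x_n]$ be graded by positive integers $w_1\le\dots\le w_n$, and let $\m=(x_1,\dots,x_n)$. Throughout, $f\in\m^3$ is homogeneous of degree $d$ and has an isolated critical point. Write
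$$J=(\partial_1f,\dots,\partial_nf),\qquad A=S/J,\qquad \mu=\dim A.$$
We call $f$ \emph{decomposable} if a graded automorphism of $S$ takes it to a sum $f'(x')+f''(x'')$ in two disjoint nonempty sets of variables. Every $f$ is equivalent to a sum of indecomposable polynomials. We call $f$ \emph{odd} if $f(-x)=-f(x)$.

Let $E\to\C^n$ be the Hodge bundle of $L^2$ harmonic forms of the potentials $f_t=f-\sum t_ix_i$. Let $D$ be its Berry connection, and let $C_i$ be the operator induced by multiplication by $x_i$.

\begin{df}
The \emph{$tt^*$ holonomy algebra} $\hol(f)\subset\End E_0$ is the complex Lie algebra generated by all $D$-parallel transports to $0$ of the operators $C_i$ and $C_i^\dagger$.
\end{df}

By the $tt^*$ equations and the Ambrose--Singer theorem, it contains the holonomy algebra of $D$.

\begin{thm}\label{main}
Let $f$ be indecomposable. Then either
$$\hol(f)=\begin{cases}
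\fsl_\mu,& f\text{ not odd},\\
\fsp_\mu,& f\text{ odd and }n\text{ odd},\\
\fso_\mu,& f\text{ odd and }n\text{ even},
\end{cases}$$
or $A\cong H^*(X,\C)$, where $X$ and $\hol(f)$ appear in one row of the following table.
\end{thm}

\begin{center}
\begin{tabular}{llll}
$X$ & $(w_i;d)$ up to scale & algebra & representation\\ \hline
$Gr(k,m)$, $2\le k\le \frac m2$, $m\ge5$ & $(1,\dots,k;\,m+1)$ & $\fsl_m$ & $\Lambda^k\C^m$\\
$OG(r,2r)$, $r\ge4$ & $(\text{odd }j<r;\,2r-1)$ & $\fso_{2r-1}$ or $\fso_{2r}$ & spin, $\mu=2^{r-1}$\\
Cayley plane & $(1,4;\,13)$ & $E_6$ & $\mu=27$\\
Freudenthal variety & $(1,5,9;\,19)$ & $E_7$ & $\mu=56$
\end{tabular}
\end{center}

By \cite{MY}, the algebra $H^*(X,\C)$ determines $f$ up to a change of coordinates. So each $X$ gives one singularity, its Kazama--Suzuki potential. Theorem \ref{main} holds in every system of homogeneous coordinates. For the converse, the coordinates have to be chosen.

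\begin{thm}\label{converse}
For each $X$ in the table there is an indecomposable $f$ with $A\cong H^*(X,\C)$ and with $\hol(f)$ equal to $\fsl_m$, $\fso_{2r-1}$, $E_6$ or $E_7$ respectively.
\end{thm}

For example, among the simple and parabolic singularities treated in \cite{F}, the exceptions are $D_8$ and one member of the family $J_{10}$.

The period matrix of $f_t$ has entries $\int_\Gamma\varphi\,e^{f_t}dx$, where $\Gamma$ runs over a basis of Lefschetz thimbles and $\varphi$ over homogeneous polynomials giving a basis of $A$. Let $G_f$ be its differential Galois group over $\C(t)$.

\begin{crl}\label{galois}
The group $G_f$ is connected, and Theorems \ref{main} and \ref{converse} hold for its Lie algebra. In particular, if $f$ is indecomposable, not odd and not in the table, the periods generate a field of transcendence degree $\mu^2-1$ over $\C(t)$.
\end{crl}

\subsection{Relation to other work}

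The first step of the proof is that $E_0$ is a minuscule representation, because the graph of $df$ is connected. This idea is due to Kr\"amer \cite{Kr}, who used the Gauss map of a subvariety of an abelian variety. In that setting, non-classical groups were studied in \cite{LS,JKLM,KLM}. There products give tensor products, symmetric powers of curves give exterior powers, and cubic threefolds give $E_6$.

Our main work is to recover the singularity from a non-classical representation. For exterior powers and spin representations we study the commuting nilpotent operators $C_i(0)$. For $E_6$ and $E_7$ we combine a divisibility property of the Hessian with an identity for the fourth moment of the spectrum of $f$. This is done in Sections 2 and 3. Section 4 proves Theorem \ref{converse}. It gives a rigorous form to the picture of \cite{LVW,LW,EWY}, using Airy connections and K.~Saito's primitive derivation \cite{Sa}. Section 5 treats the periods.

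\subsection{Further problems}

We do not determine the holonomy of $D$ alone, which can be smaller. We also do not treat tame polynomials that are not quasi-homogeneous.

\section{The Hodge bundle and its Lie structures}

\subsection{The Hodge bundle}

Since the singularity is isolated and $f\in\m^3$, for each $i$ some monomial $x_i^ax_j$ with $a\ge2$ occurs in $f$. Hence
\begin{equation}\label{wt}
2w_i+w_1\le d.
\end{equation}
The algebra $A$ is a complete intersection with $J\subset\m^2$, so $\mu\ge2^n$. Its Hilbert series is
\begin{equation}\label{hilb}
\prod_i\frac{1-T^{d-w_i}}{1-T^{w_i}}.
\end{equation}
Its socle is spanned by the Hessian determinant $\Hess f$, of degree $\sigma=\sum(d-2w_i)$.

Give $t_i$ the degree $d-w_i$. Through $t_i=\partial_if$, the ring $S$ is a free graded $\C[t]$-module of rank $\mu$. We use the following results of \cite[\S\S2.5, 4.1, 4.2, 4.4]{F}. For potentials with degenerate critical points see also \cite{T,LiW}.
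\begin{enumerate}
\item[(H1)] As a holomorphic bundle, $E$ is given by the $\C[t]$-module $S$, and $C_i$ is multiplication by $x_i$. In particular $E_0=A$.
\item[(H2)] $D$ is the Chern connection of the $L^2$ metric, and $[D_i,D_{\bar j}]=-[C_i,C_j^\dagger]$.
\item[(H3)] Complex conjugation of forms is a parallel real structure. Together with the metric it defines a symmetric bilinear form $\eta$, for which $C_i$ and $C_i^\dagger$ are symmetric.
\end{enumerate}
Multiplication of $(p,q)$-forms by $e^{ip\theta}$ is a unitary equivalence between the complexes of $f_t$ and $e^{i\theta}f_t$. Combining it with a rotation of the coordinates gives one more property.
\begin{enumerate}
\item[(H4)] The circle action on $E$ defined by the grading is isometric and multiplies $\eta$ by a character. If $f$ is odd, then $x\mapsto-x$ induces a holomorphic isometric involution $\iota$ of $E$ over the identity of $\C^n$.
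\end{enumerate}
The trace of $C_i$ is a polynomial in $t$ of degree $w_i$. By \eqref{wt} it vanishes.

\subsection{Lie structures}

\begin{df}
A \emph{Lie structure} for $f$ is a holomorphic bundle of Lie subalgebras $\g_t\subset\fsl(E_t)$ such that
\begin{enumerate}
\item the pairs $(\g_t,E_t)$ are isomorphic completely reducible representations;
\item $C_i(t)\in\g_t$ for all $i$ and $t$;
\item $\g_0$ is a graded subspace of $\End A$.
\end{enumerate}
\end{df}

The parallel transports of $\hol(f)$ form a Lie structure. Indeed, a parallel subbundle is holomorphic, the fibres are closed under $\dagger$, and (3) follows from (H4).

Fix a Lie structure. Write $\g=\g_0$, and write $V$ for the $\g$-module $A$. An endomorphism of $V$ commuting with $\g$ is $A$-linear, and $A$ has no nontrivial idempotents. So $V$ is irreducible and $\g$ is semisimple. The normalizer of $\g$ in $\fsl(V)$ is then $\g$ itself. By (3), the operator
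$$H=\deg-\sigma/2$$
lies in $\g$. By Grauert's Oka principle we may identify all $(\g_t,E_t)$ with $(\g,V)$, holomorphically in $t$.

\begin{lm}\label{minus}
$V$ is minuscule. If $t$ is a regular value of $\nabla f$, the evaluations at the points of $(\nabla f)^{-1}(t)$ form a basis of $V^*$ consisting of weight vectors for a Cartan subalgebra containing the $C_i(t)$.
\end{lm}

\begin{proof}
At such $t$ the $C_i(t)$ are simultaneously diagonalizable, with one-dimensional joint eigenspaces. Their centralizer in $\g$ is therefore a Cartan subalgebra with these weight spaces. The length of the weight attached to a point $x$, measured by the trace form, is locally constant in $x$. The set of points lying over regular values is connected. So all weights have the length of the highest weight, and they form one Weyl orbit.
\end{proof}

\begin{lm}\label{form}
If $\g$ preserves a nonzero bilinear form $B$, then $f$ is odd and $B$ is $(-1)^n$-symmetric.
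\end{lm}

\begin{proof}
The form is nondegenerate and the $C_i(t)$ are skew. Their joint spectrum is thus stable under $x\mapsto -x$. Hence $\nabla f$ is even and $f$ is odd. On $A$ we have $B(a,b)=B(1,a(-x)b(x))$. Since $H\in\g$, the functional $B(1,\cdot)$ is supported in degree $\sigma$. Finally $(\Hess f)(-x)=(-1)^n(\Hess f)(x)$.
\end{proof}

\subsection{Splitting}

\begin{prop}\label{split}
Suppose that $V=V_1\otimes V_2$ with $\dim V_j\ge2$, and that $H$ and all $C_i(0)$ lie in $\fsl(V_1)\oplus\fsl(V_2)$. Then $f$ is decomposable. In particular, $\g$ is simple if $f$ is indecomposable.
\end{prop}

\begin{proof}
The components of the $C_i(0)$ generate commutative graded algebras $A_j\subset\End V_j$. Since $A$ is its own commutant, $A=A_1\otimes A_2$. Since $V$ is cyclic, $A_j\ne\C$. Lifting minimal homogeneous generators gives coordinates $(x',x'')$ in which $J=J'S+J''S$, with $J'\subset(\m')^2$ and $J''\subset(\m'')^2$. Restriction to the two coordinate subspaces gives
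$$J/\m J\cong J'/\m'J'\oplus J''/\m''J''.$$

Put $f_0=f(x',0)+f(0,x'')$ and $g=(\partial f/\partial x'_i)(0,x'')$. Since $\partial f/\partial x''_j\in J$ and $J'\subset(\m')^2$, all partial derivatives of $g$ lie in $J''$. By Euler's formula, $g\in\m''J''$. The same holds with $x'$ and $x''$ exchanged. So the partial derivatives of $f$ and $f_0$ agree modulo $\m J$.

It follows that every polynomial on the line through $f$ and $f_0$ has Jacobian ideal $J$. At each of them, the tangent space to the orbit of the group of graded automorphisms is $J_d$, and this space contains $f-f_0$. By Mather's lemma \cite[Lemma 3.1]{Ma}, the line lies in one orbit.
\end{proof}

\subsection{Recognizing a cohomology ring}

Suppose that $\g$ is simple and simply laced. Let $X=G/P\subset\mathbb P(V^*)$ be the closed orbit, and let $N=\dim X$.

\begin{prop}\label{recog}
Let $\ell$ be a homogeneous linear form in the $x_i$, of weight $w$. Let $\ell(t)\in\g$ be multiplication by $\ell$ on $E_t$.
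\begin{enumerate}
\item If $\ell(0)$ is a regular nilpotent element, then $A\cong H^*(X,\C)$.
\item If $\ell(t)$ is regular semisimple for generic $t$, then $\sigma\le Nw$. In case of equality, $A\cong H^*(X,\C)$.
\end{enumerate}
\end{prop}

\begin{proof}
The map $x\mapsto(\nabla f(x),[\mathrm{ev}_x])$ is a closed embedding into $\C^n\times\mathbb P(V^*)$. By Lemma \ref{minus} its image $\Sigma$ lies in $\C^n\times X$.

Let $\ft$ be a Cartan subalgebra in $\operatorname{Lie}P$, and let $W_P\subset W$ be the Weyl groups. An element $p\in\C[\ft]^{W_P}$ is a $P$-invariant polynomial on $\operatorname{Lie}P$. The operator $\ell(\nabla f(x))$ fixes the point $[\mathrm{ev}_x]$, so we can conjugate it into $\operatorname{Lie}P$ and apply $p$. This defines an entire function $\phi(p)$ of $x$.

Let $p$ be homogeneous. Near a generic point, $\phi(p)$ is a homogeneous polynomial in the values of $\ell$ on the fibre of $\nabla f$. So it satisfies Euler's equation, and it is an element of $S$ of degree $w\deg p$. If $p$ is $W$-invariant, then $\phi(p)\in\C[t]$. Borel's presentation therefore gives a homomorphism
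$$\bar\phi:\ H^*(X,\C)=\C[\ft]^{W_P}/(\C[\ft]^W_+)\longrightarrow A.$$
Both sides have dimension $\mu$. Thus $\bar\phi$ is an isomorphism as soon as it is nonzero on the socle $H^{2N}(X)$.

(1) The character $\omega$ defining the embedding of $X$ satisfies $\phi(\omega)=\ell$. A regular nilpotent element has a Jordan block of size $N+1$ on $V$. So $\bar\phi(\omega^N)\ne0$.

(2) Let $\varepsilon$ be the product of the roots in $\g/\operatorname{Lie}P$. By hypothesis $\phi(\varepsilon)\ne0$. The operators $\ell(t)$ define a vertical vector field on $\C^n\times X$ that vanishes on $\Sigma$. Write it as $\sum a_j\partial/\partial y_j$ in local coordinates $y$ on $X$. Then $\phi(\varepsilon)=\pm\det(\partial a_j/\partial y_k)|_\Sigma$.

The $dy_k$ generate $\Omega_{\Sigma/\C^n}$, and the rows of this matrix are relations among them. So $\phi(\varepsilon)$ lies in the zeroth Fitting ideal of $\Omega_{\Sigma/\C^n}$, which is $(\Hess f)$. Hence $\sigma\le Nw$. In case of equality, $\phi(\varepsilon)$ is a nonzero constant multiple of $\Hess f$, so it is nonzero in $A$.
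\end{proof}

\section{The non-classical representations}

\subsection{The first layer of $V$}

Let $\g$ be simple and simply laced, and let $L$ be the span of $x_1,\dots,x_n$. We view $L$ inside $\g$, through multiplication on $A$. Choose a Cartan subalgebra containing $H$. The vector $1$ spans the lowest eigenspace of $H$, so it is a weight vector. Its minuscule weight defines gradings
$$\g=\fn^-\oplus\mathfrak l\oplus\fn,\qquad V=\C\cdot1\oplus\fn\cdot1\oplus\fn^2\cdot1\oplus\cdots,$$
where $\fn$ is abelian and $\fn\cong\fn\cdot1$.

The operator $\ad H$ is positive on $\fn$ and negative on $\fn^-$. So each $y\in L$ has the form $y=\bar y+c_y$, with $\bar y\in\mathfrak l$ nilpotent and $c_y\in\fn$. Commutativity of $L$ says that
\begin{equation}\label{coc}
[\bar y,\bar z]=0,\qquad \bar y\cdot c_z=\bar z\cdot c_y\qquad(y,z\in L).
\end{equation}
We make every $\mathfrak l$-module an $S$-module through $y\mapsto\bar y$. The quotient $\C\cdot1\oplus\fn\cdot1$ of $V$ is generated by $1$. Therefore
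\begin{equation}\label{gen}
\text{the elements }c_y\text{ generate the }S\text{-module }\fn.
\end{equation}

\subsection{Exterior powers}

\begin{prop}\label{typeA}
If $\g=\fsl_m$ and $V=\Lambda^k\C^m$ with $2\le k\le m-2$, then $L$ contains a homogeneous regular nilpotent element.
\end{prop}

\begin{proof}
Write $\C^m=U^*\oplus K$ and $\fn=U\otimes K$, where $U$ and $K$ have dimensions $k$ and $m-k$. By \eqref{gen}, the map
$$c^0:L\to(U/\m U)\otimes(K/\m K)$$
is onto. For $0\ne g\in(K/\m K)^*$, let $c_y^g\in U$ be the contraction of $c_y$ with $g$, and put $L_g=\{y:c_y^g\in\m U\}$. For $y\in L_g$, \eqref{coc} gives $\bar yc_z^g=\bar zc_y^g\in\m^2U$. The $c_z^g$ generate $U$, so
\begin{equation}\label{Lg}
\bar yU\subset\m^2U\qquad(y\in L_g).
\end{equation}

Suppose that there are two independent functionals $g,g'$. Then $L_g+L_{g'}=L$, so $\m U=0$. Now $\dim U/\m U\ge2$, and the symmetric argument gives $\m K=0$. This implies $n\ge k(m-k)\ge m$, contrary to $2^n\le\binom mk$.

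So $K/\m K$ is a line, and by symmetry so is $U/\m U$. Choose a homogeneous $\ell\in L$ with $c^0(\ell)\ne0$. By \eqref{Lg} and Nakayama's lemma, $\m U=\bar\ell U$. Thus $\bar\ell$ has one Jordan block on $U$, and likewise on $K$. Moreover $c_\ell$ maps the kernel of $\bar\ell$ on $U^*$ to a line outside $\bar\ell K$. Hence the kernel of $\ell$ on $\C^m$ is a line.
\end{proof}

\subsection{Spin representations}

\begin{prop}\label{typeD}
Let $\g=\fso_{2r}$ with $r\ge5$, and let $V$ be a half-spin representation. Then $L$ contains a homogeneous regular nilpotent element, or $f$ is decomposable.
\end{prop}

\begin{proof}
The vector representation is $Y=U\oplus U^*$, with $\mathfrak l=\mathfrak{gl}(U)$, $\fn=\Lambda^2U$ and $V=\Lambda^{\rm even}U$. On $U$ we have $y=\bar y$, and we omit the bar on $U$ and $\Lambda^2U$. Put $U_j=\m^jU/\m^{j+1}U$. Give $\Lambda^2U$ the induced filtration, whose graded pieces are
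$$\Lambda^2U_0,\qquad U_0\wedge U_1,\qquad \Lambda^2U_1\oplus(U_0\wedge U_2),\qquad\dots$$
By \eqref{gen}, the leading term $c^0:L\to\Lambda^2U_0$ is onto. Let $L_0$ be its kernel. If $\dim U_0\ge2$ and $z\in L_0$, then by \eqref{coc} the map $\Lambda^2U_0\to U_0\wedge U_1$ induced by $z$ vanishes. Hence
\begin{equation}\label{L0}
zU\subset\m^2U\qquad(z\in L_0,\ \dim U_0\ge2).
\end{equation}

\smallskip
\emph{Step 1: $\dim U_0\le2$.} Suppose not. By \eqref{L0}, each functional on $U_1$ turns the action of $L$ into a linear map $p:\Lambda^2U_0\to U_0^*$. Equation \eqref{coc} becomes $p(\alpha)\lrcorner\beta=p(\beta)\lrcorner\alpha$. Take $\alpha=e_1\wedge e_2$ and $\beta=e_1\wedge e_3$, for any independent $e_1,e_2,e_3$. We obtain
$$p(e_1\wedge e_2)(e_1)=0,\qquad p(e_1\wedge e_2)(e_3)=p(e_1\wedge e_3)(e_2).$$
So $p$ is an alternating trilinear form that is symmetric in two arguments. Hence $p=0$ and $U_1=0$. Then $n\ge\binom r2$, contrary to $2^n\le2^{r-1}$.

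\smallskip
\emph{Step 2: $\dim U_0\ne2$.} Otherwise choose $y$ with $c^0_y=e\wedge e'\ne0$. By \eqref{L0}, $U_j=y^jU_0$. Each $z\in L_0$ induces an operator of degree two on $\bigoplus U_j$ that commutes with $y$. Let $c^1_z\in U_0\wedge U_1$ be the class of $c_z$. By \eqref{gen}, these classes and $y(e\wedge e')$ span $U_0\wedge U_1$. By \eqref{coc},
\begin{equation}\label{two}
yc^1_z=z(e\wedge e')\in U_0\wedge U_2.
\end{equation}

Suppose that $\dim U_1=1$. We may assume $ye'=0$ in $U_1$. Some $z\in L_0$ has $c^1_z=e\wedge ye+\beta\,e'\wedge ye$. Then \eqref{two} gives $ze'=y^2e$, so $y^3e=zye'=0$. This forces $r\le4$.

Suppose that $\dim U_1=2$. Since $r\ge5$, we may assume $y^2e\ne0$ in $U_2$. By \eqref{two} the $c^1_z$ lie in the kernel of the map $U_0\wedge U_1\to\Lambda^2U_1$ induced by $y$. This kernel does not contain $y(e\wedge e')$, so the $c_z^1$ fill it. Choose $z,z'\in L_0$ with $c^1_z=e\wedge ye$ and $c^1_{z'}=e'\wedge ye'$. By \eqref{two},
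$$ze=0,\qquad ze'=y^2e,\qquad z'e=-y^2e',\qquad z'e'=0.$$
The component of $zc_{z'}=z'c_z$ in $U_1\otimes U_2$ is $-ye'\otimes y^2e=ye\otimes y^2e'$. Since $ye$ and $ye'$ are independent, $y^2e=0$. This is a contradiction.

\smallskip
\emph{Step 3: the cyclic case.} Now $U=Se$, with $e$ homogeneous for $H$. Define $\psi,\varphi:L\to U_1$ by $\psi(y)=ye$ and $c_y\equiv e\wedge\varphi(y)$. Both maps are onto, the second by \eqref{gen}. Equation \eqref{coc} gives
\begin{equation}\label{three}
\psi(y)\wedge\varphi(z)=\psi(z)\wedge\varphi(y),\qquad y\varphi(z)=z\varphi(y)\ \text{ in }U_2.
\end{equation}

If $\dim U_1=1$, then $U_2\ne0$, and the second equation shows that $\psi$ and $\varphi$ are proportional. Take a homogeneous $\ell$ with $\psi(\ell)\ne0$. It has a nonzero component in every simple root space of the Borel subalgebra defined by the flag $\m^jU$. So it is regular nilpotent.

Let $\dim U_1\ge2$. The first equation gives $\ker\psi\subset\ker\varphi$, so $\varphi=Q\psi$ with $Q\in GL(U_1)$. It also says that $Q$, acting as a derivation, kills $\Lambda^2U_1$. Hence $\dim U_1=2$, and $Q$ has eigenvalues $\pm\kappa\ne0$. The invertible map $Q$ is homogeneous of degree $-2\deg e$, so $\deg e=0$. It remains to prove that $f$ is decomposable in this case.

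\smallskip
\emph{Step 4: a normal form.} Choose homogeneous $y,z\in L$, of weights $a\le b$, such that $\psi(y)$ and $\psi(z)$ are eigenvectors of $Q$, with eigenvalues $\kappa$ and $-\kappa$. They generate the image of $S$ in $\End U$. By \eqref{three}, $yze\in\m^3U$. Comparing degrees, we find $z_0=z-\gamma y^j$, homogeneous of weight $b$ with $j\ge2$ or $\gamma=0$, such that $yz_0=0$ on $U$. Therefore
$$U=U'\oplus U'',\qquad U'=\langle e,ye,\dots,y^pe\rangle,\qquad U''=\langle z_0e,\dots,z_0^qe\rangle,$$
where $p,q\ge1$, $y^{p+1}e=0$ and $yU''=0$.

The least degree in $\Lambda^2U$ is $a$, so $c_y=\kappa\,e\wedge ye$ exactly. Thus $y$ is a regular nilpotent element of $\fso(U'\oplus U'^*)$. We obtain a graded orthogonal decomposition $Y=Y_1\oplus Y_2$. On $Y_1$ the element $y$ has one Jordan block of size $2p+1$, with kernel spanned by $s=y^pe$. It vanishes on
$$Y_2=U''^*\oplus\C v_0\oplus U'',\qquad v_0=e+\beta e^*,$$
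for a suitable $\beta\neq0$. The space $Y_2$ has one line in each degree $jb$ with $|j|\le q$.

Identify $\fso(Y)$ with $\Lambda^2Y$. An element $u$ commuting with $y$ has the form
$$u=g_u(y)+u_2+v_u\wedge s,$$
where $g_u$ is an odd polynomial, $u_2\in\fso(Y_2)$ and $v_u\in Y_2$. If $u$ also commutes with $z$, then
\begin{equation}\label{zu}
z_2v_u=u_2v_z.
\end{equation}
The two terms of $yv_0$ cancel, and the eigenvalues of $Q$ are opposite. Hence $zv_0\equiv2ze$ modulo $\m^2U$. So $z_2$ maps the line of degree $jb$ onto the next one for $0\le j<q$. By skew-symmetry, $z_2$ has a single Jordan block on $Y_2$.

\smallskip
\emph{Step 5: use of the Hilbert series.} The Hilbert series of $\Lambda^{\rm even}U$ is
$$\prod_{j=1}^p(1+T^{ja})\prod_{j=1}^q(1+T^{jb}).$$
Write it as $\prod_k(1-T^k)^{\nu(k)}$. The exponents are unique, and $\nu=\nu_{a,p}+\nu_{b,q}$, where $\nu_{a,p}=\sum_{j\le p}(\delta_{2ja}-\delta_{ja})$. The function $\nu_{a,p}$ is antisymmetric under $k\mapsto(2p+1)a-k$. By \eqref{hilb}, $\nu$ is antisymmetric under $k\mapsto d-k$. The extreme points of its support therefore give
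\begin{equation}\label{dd}
d=a+2\max(pa,qb).
\end{equation}

Suppose that $v_z\notin z_2Y_2$. Then $v_z$ has degree $-qb$, so $pa=(q+1)b$ and $d=(2p+1)a$. Hence $\nu_{b,q}$ is also antisymmetric under $k\mapsto d-k$. This gives $d=(2q+1)b<2pa$, a contradiction.

So $v_z=z_2v'$ for a homogeneous $v'$. The element $v'\wedge s$ has degree zero and commutes with $y$. After moving the decomposition of $Y$ by the unipotent group it generates, we may assume $v_z=0$. Let $u=x_i$. By \eqref{zu}, $v_u$ lies in degree $qb$. If $v_u\ne0$, then $w_i=pa+qb$, which exceeds $d/2$ by \eqref{dd}. This contradicts \eqref{wt}.

Thus $L$ and $H$ lie in $\fso(Y_1)\oplus\fso(Y_2)$. The restriction of $V$ to this algebra is the tensor product of two spin representations, of dimensions $2^p$ and $2^q$. By Proposition \ref{split}, $f$ is decomposable.
\end{proof}

\subsection{The algebras $E_6$ and $E_7$}

\begin{prop}\label{typeE}
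If $\g$ is of type $E_6$ or $E_7$, then $A\cong H^*(X,\C)$.
\end{prop}

\begin{proof}
Let $r$ be the rank, so that $(r,\mu,N)=(6,27,16)$ or $(7,56,27)$. Every $W$-invariant polynomial of degree at most four is a polynomial in the invariant quadratic form. So for polynomials of degree at most four, the average over the weights of $V$ equals the average over the sphere through them.

\smallskip
\emph{Step 1: $\sigma\le Nw_1$.} For generic $t$, let $\Phi_0$ be the set of roots vanishing on $C_1(t)$, and put $Q(\lambda)=\sum_{\alpha\in\Phi_0}(\lambda,\alpha)^2$. By the connectedness argument of Lemma \ref{minus}, $Q$ takes one value $Q_0$ on all weights. Averaging $(Q-Q_0)^2$ shows that $Q$ is constant on the sphere. But $Q$ is degenerate, since $C_1(t)\ne0$. So $\Phi_0$ is empty, and Proposition \ref{recog}(2) applies to $x_1$. We must prove that $\sigma=Nw_1$.

\smallskip
\emph{Step 2: the fourth moment.} Put
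$$c_i=1-2w_i/d\in(0,1),\qquad \hat c=\sum c_i=\sigma/d,\qquad v=\hat c/N.$$
Step 1 and \eqref{wt} give $v\le w_1/d\le c_i\le1-2v$. Our aim is $c_1=1-2v$.

Give the eigenvalues of $H/d$, counted with multiplicity, the uniform distribution. Expanding the logarithm of \eqref{hilb} at $T=1$ gives its cumulants
$$\kappa_2=\frac{\hat c}{12},\qquad\kappa_4=-\frac1{240}\sum(c_i+c_i^3).$$
A linear function on a sphere in $\mathbb R^r$ has $\kappa_4=-6\kappa_2^2/(r+2)$. Together with the value of \eqref{hilb} at $T=1$, this yields
\begin{equation}\label{mom}
\mu=\prod\frac{1+c_i}{1-c_i},\qquad \sum c_i^3=\frac{10\,\hat c^2}{r+2}-\hat c.
\end{equation}
In particular $\hat c<(r+2)/5$. The functions $\log\frac{1+c}{1-c}$ and $c^3$ are strictly convex on $[0,1)$ and vanish at $0$. So both the product and the sum in \eqref{mom} increase under majorization, where tuples are padded with zeros.

\smallskip
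\emph{Step 3: $E_6$.} Here $v<1/10$. If $v\le1/18$, then $\hat c\le8/9$ and $\mu\le17$. So $v>1/18$, and $(c_i)$ is majorized by $(1-2v,18v-1)$. Thus
$$27\le\frac{9(1-v)}{1-9v},\qquad 320v^2-16v\le(1-2v)^3+(18v-1)^3.$$
The first inequality says $v\ge1/13$. The second says $(13v-1)(7v-1)\ge0$, so $v\le1/13$. Hence equality holds, and strict convexity gives $c_1=1-2v$.

\smallskip
\emph{Step 4: $E_7$.} Here $v<1/15$. For $n=1$ the second equation of \eqref{mom} has no positive solution. For $n=2$, eliminating $c_1c_2$ gives
$$495\,\hat c^2-2089\,\hat c+1980=0.$$
The discriminant $13\cdot109\cdot313$ is not a square, whereas $\hat c$ is rational. So $n\ge3$.

If $v\le1/27$, majorization by $(25v,v,v)$ gives $\mu\le26(14/13)^2<56$. So $v>1/27$, and $(c_i)$ is majorized by $(1-2v,28v-1,v)$. Thus
$$56\le\frac{14(1+v)}{1-14v},\qquad 810v^2-27v\le(1-2v)^3+(28v-1)^3+v^3.$$
The first inequality says $v\ge1/19$. The second says $(19v-1)(11v-1)\ge0$, so $v\le1/19$. Again $c_1=1-2v$.
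\end{proof}

\subsection{Proof of the classification}

\begin{thm}\label{alg}
Let $f$ be indecomposable, and fix any Lie structure. Then one of the following holds.
\begin{enumerate}
\item $\g=\fsl(V)$.
\item $f$ is odd, and $\g$ is $\fsp(V)$ for $n$ odd and $\fso(V)$ for $n$ even.
\item $A\cong H^*(X,\C)$, where $X$ and $\g$ appear in one row of the table.
\end{enumerate}
\end{thm}

\begin{proof}
By Proposition \ref{split} and Lemma \ref{minus}, $\g$ is simple and $V$ is minuscule. If $V$ is the standard representation of a classical algebra, use Lemma \ref{form}. The remaining minuscule representations are
\begin{itemize}
\item $\Lambda^k\C^m$, with $m\ge5$ and $2\le k\le m-2$;
\item the spin representations of $\fso_{2r-1}$ with $r\ge4$, and the half-spin representations of $\fso_{2r}$ with $r\ge5$;
\item those of $E_6$ and $E_7$.
\end{itemize}
Our trivialization of $E$ allows us to enlarge a Lie structure of type $\fso_{2r-1}$ to one of type $\fso_{2r}$. So Propositions \ref{recog}, \ref{typeA}, \ref{typeD} and \ref{typeE} cover all cases except the spin representation of $\fso_7$.

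That representation is orthogonal of dimension $8$. By Lemma \ref{form} and $2^n\le8$, we have $n=2$. By Arnold's classification \cite{AGV}, $f$ is of type $D_8$ or $E_8$. The second is decomposable. The Jacobian algebra of the first is $\C[x,y]/(xy,y^2-x^6)$. This is the cohomology ring of the six-dimensional quadric $OG(4,8)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{alg} to $\hol(f)$. If $f$ is odd, the holomorphic isometry $\iota$ is parallel and anticommutes with $C_i$ and $C_i^\dagger$. So $\hol(f)$ preserves the form $\eta(\iota\,\cdot,\cdot)$. Then case (1) occurs only as $\fsl_2=\fsp_2$.
\end{proof}

\section{The Kazama--Suzuki potentials}

\subsection{Parallel tensors}

\begin{lm}\label{par}
Let $\pi$ be a holomorphic section of $\End(\End E)$ that is homogeneous of degree zero and commutes with all $\ad C_i$. Then $\pi$ is parallel and commutes with all $\ad C_i^\dagger$.
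\end{lm}

\begin{proof}
By (H2), we have
\begin{equation}\label{boch}
\partial_i\bar\partial_i|\pi|^2=|D_i\pi|^2+|[\ad C_i^\dagger,\pi]|^2.
\end{equation}
The same formula holds in every complex direction, so $|\pi|^2$ is plurisubharmonic. We use Simpson's estimate (\cite{Si}, \cite[\S2]{Mo}). It says that the Higgs field $\theta\,d\zeta$ of a harmonic bundle of rank $\mu$ on the unit disc satisfies $|\theta(0)|\le K_\mu(1+R)$, where $R$ bounds the eigenvalues of $\theta$ on the disc.

Let $t_0$ be a regular value of $\nabla f$. Take a disc through $t_0$ along which the Higgs field $\theta$ has distinct eigenvalues at $t_0$, with eigenvectors $e_a$. Pull back the structure by the action of $\rho\in\C^*$, where $|\rho|\ge1$. On this disc we get metrics $|\cdot|_\rho$ and Higgs fields $\rho^d\theta$. By the estimate, $|\theta(t_0)|_\rho$ is bounded. The eigenprojections of $\theta(t_0)$ are fixed polynomials in it, so they are bounded too.

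By (H3), the norm of the projection onto $e_a$ is $|e_a|_\rho^2/|(\rho^*\eta)(e_a,e_a)|$, and it is at least $1$. By (H4) and holomorphy, $\rho^*\eta$ is a scalar multiple of $\eta$. So the norms $|e_a|_\rho$ are uniformly comparable to one another. Since $\rho^*\pi=\pi$, it follows that $|\pi|(\rho\cdot t_0)$ is bounded.

A bounded subharmonic function of $\rho\in\C$ is constant. So $|\pi|(t_0)=|\pi|(0)$. Regular values are dense, hence $|\pi|$ is constant, and \eqref{boch} gives the result.
\end{proof}

\subsection{A flat connection on the Kostant slice}

Let $\g$ be $\fsl_m$, $\fso_{2r-1}$, $E_6$ or $E_7$, and let $V$ be its representation in the table. Let $h$ be the Coxeter number, and let $m_1<\dots<m_l=h-1$ be the exponents. Give $\g$ the principal grading, with a regular nilpotent element $e$ of degree one. The Kostant slice is
$$K(s)=e+\sum_js_jp_j,\qquad\deg p_j=-m_j,\quad\deg s_j=m_j+1.$$
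Put $R=\C[s]\cong\C[\ft]^W$ and $\tau=s_l$. We use three known facts.
\begin{itemize}
\item The kernel $\fc$ of $\ad K$ on $\g\otimes R$ is an abelian direct summand, free on generators of degrees $m_j$. The cokernel is free on the $p_j$ \cite{Ko2}.
\item For fixed $s_1,\dots,s_{l-1}$ and large $|\tau|$, the element $K$ is regular semisimple, and its monodromy around $\tau=\infty$ is a Coxeter element. This follows by scaling from the properties of the cyclic element $e+p_l$ \cite{Ko1}.
\item The centralizer $\g^e$ generates $V$ from its lowest vector $v$. The algebra it generates in $\End V$ is isomorphic to $H^*(X,\C)$, with degree $j$ corresponding to $H^{2j}$ \cite{Gi}.
\end{itemize}

\begin{lm}\label{delta}
The map $\delta:\fc\to\operatorname{coker}\ad K$ induced by $\partial_\tau$ is bijective.
\end{lm}

\begin{proof}
Suppose that $\delta b=0$. After diagonalizing $K$ locally, $b$ becomes an element of $\ft$ independent of $\tau$. It is then fixed by a Coxeter element, so it is zero. The map $\delta$ lowers degrees by $h$, and the sets $\{m_j-h\}$ and $\{-m_j\}$ coincide. A comparison of Hilbert series gives surjectivity.
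\end{proof}

Let $\hbar$ have degree $h+1$, and put $\mathcal D=\hbar\partial_\tau+\ad K$. This operator is injective on $\g\otimes R[\hbar]$, since the lowest $\hbar$-term of an element of its kernel lies in $\ker\delta$.

We solve $\mathcal DB_j=\hbar p_j$ with $B_j=\sum_k\hbar^kB_j^k$ homogeneous of degree $h-m_j$. Take $B_j^0=\delta^{-1}p_j$. At each later step, the equation determines $B_j^k$ modulo $\fc$. By Lemma \ref{delta} we can choose it so that $\partial_\tau B_j^k$ lies in the image of $\ad K$, which makes the next step solvable. The process stops for reasons of degree. By uniqueness, $B_l=K$.

Each operator $\hbar\partial_{s_j}+B_j$ commutes with $\hbar\partial_\tau+K$. So their mutual commutators are killed by $\mathcal D$, and they vanish. The map $\delta$ is linear over $\C[s_1,\dots,s_{l-1}]$, and the $B_j^0$ have degree less than $h$. Hence the $B_j^0(0)$ form a basis of $\g^e$.

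\subsection{Proof of Theorem \ref{converse}}

Let $\mathcal A\subset\End V\otimes R$ be the $R$-algebra generated by $\fc$. By Nakayama's lemma, $V\otimes R=\mathcal Av\cong\mathcal A$. Taking the eigenvalue on one weight line defines a homomorphism $\mathcal A\to\C[\ft]^{W_P}$, where $W_P$ is the stabilizer of that weight. It is injective because all weights are conjugate. Both sides are free over $R$ with fibre $H^*(X,\C)$, so it is an isomorphism.

The ring $H^*(X,\C)$ is minimally generated in the degrees $w$ shown in the table. Let $I$ be the set of $j$ for which $h-m_j$ is one of these degrees, and put $n=|I|$. The $B_j^0(0)$ with $j\in I$ are then minimal generators. The relevant degrees are as follows.
\begin{center}
\begin{tabular}{lll}
$\g$ & $\deg s_j=h+1-w$, for $j\in I$ & degrees of $W_P$\\ \hline
$\fsl_m$ & $m-k+1,\dots,m$ & $1,\dots,k$ and $2,\dots,m-k$\\
$\fso_{2r-1}$ & at least $r$ & $1,\dots,r-1$\\
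$E_6$ & $9,12$ & $1,2,4,5,6,8$\\
$E_7$ & $10,14,18$ & $1,2,5,6,8,9,12$
\end{tabular}
\end{center}

Set $s_j=0$ for $j\notin I$. The resulting quotient of $\mathcal A$ has Krull dimension $n$, and it is generated by the $B_j^0$ and the $s_j$ with $j\in I$. In each row the two lists of degrees are disjoint, so the $s_j$ are not needed as generators. The quotient is therefore the polynomial ring in the $B_j^0$, $j\in I$.

On $\mathcal H=V\otimes\C[s_I,\hbar]$, put $x_j=-(\hbar\partial_{s_j}+B_j)$ for $j\in I$. These operators commute, and $\mathcal H/\hbar\mathcal H$ is free on $v$ over $\C[x]$. Hence $\mathcal H$ is free on $v$ over $\C[x,\hbar]$. Write $s_jv=a_jv$. Since $\deg a_j<\deg\hbar$, we have $a_j\in\C[x]$. The commutation relations show that $s_j$ acts as $\hbar\partial/\partial x_j+a_j$. The $s_j$ commute, so $a_j=\partial_jf$ for a homogeneous polynomial $f$ of degree $h+1$.

The Jacobian algebra of $f$ is $\mathcal H/(s,\hbar)\mathcal H\cong H^*(X,\C)$. The $x_j$ are minimal generators, so $f\in\m^3$. The generator of lowest degree is unique, and a power of it spans the socle. This is impossible for a sum in separate variables, so $f$ is indecomposable.

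With $t_j=s_j$ we have $E=\mathcal H/\hbar\mathcal H$ and $C_j=-B_j^0\in\g$. Apply Lemma \ref{par} to the projection of $\End E$ onto $\g$ that is orthogonal for the trace form. It shows that this subbundle is parallel and normalized by the $C_j^\dagger$, so it contains them. Thus $\hol(f)\subset\g$.

The algebra $\g$ is too small to contain $\fsl_\mu$, $\fsp_\mu$ or $\fso_\mu$. The varieties in the table are distinguished by their weights. Theorem \ref{main} therefore gives $\hol(f)=\g$. \qed

\section{The period matrix}

\begin{proof}[Proof of Corollary \ref{galois}]
The periods form a fundamental solution of the Gauss--Manin system $M$. This is the space $S$, on which $t_i$ acts as $\partial/\partial x_i+\partial_if$ and $\nabla_i$ acts as $-x_i$. It is a simple module over the Weyl algebra, so $G_f$ acts irreducibly. The periods are entire, and an algebraic function that is meromorphic on $\C^n$ is rational. So $G_f$ is connected.

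A homogeneous $\C[t]$-basis $\varphi_a$ of $E$ is also a basis of $M$, by the degree filtration. In this basis, the trace of the matrix of $\nabla_i$ has terms only in the degrees $w_i-kd$ with $k\ge0$. So it vanishes, and $G_f$ is semisimple. We show that its Lie algebra defines a Lie structure.

Replace $t_i$ by $t_i/s^{d-w_i}$, and use the frame $s^{\deg\varphi_a}\varphi_a$. We get a flat connection in $(t,s)$, meromorphic along $s=0$, with
$$\nabla_i=\partial_i-s^{-d}\bigl(C_i(t)+O(s)\bigr).$$
Near a regular value of $\nabla f$, choose a direction in which the leading term has distinct eigenvalues. A formal gauge transformation in $s$ diagonalizes the connection in that direction. Flatness then makes all its components diagonal.

Let $\rho_a$ be the coefficient of $s^0$ in the $a$-th diagonal entry of $\nabla_{s\partial_s}$. It does not depend on the gauge, and by flatness it does not depend on $t$. By the connectedness argument of Lemma \ref{minus}, all $\rho_a$ are equal. So the corresponding coefficients for $\End(\End M)$ vanish.

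Let $\pi$ be the horizontal projection of $\End M$ onto the Lie algebra bundle of $G_f$, orthogonal for the trace form. In the new frame, $\pi=s^{-k}(\pi_0(t)+O(s))$, where $\pi_0\ne0$ is homogeneous of degree $k$. In the diagonal gauge, choose an entry with nonzero leading term. Its logarithmic derivative under $s\partial_s$ has constant term $-k$. Horizontality therefore gives $k=0$.

So $\pi$ extends to $s=0$, and its image is a bundle of Lie algebras with nondegenerate trace form. The determinant of the Killing form relative to the trace form is a nonzero constant. Thus all fibres are semisimple, and they are conjugate by the rigidity of semisimple subalgebras \cite{Ri}. At $s=0$ the bundle is graded. It is normalized by the $C_i$, so it contains them. It is therefore a Lie structure, and Theorem \ref{alg} applies.

If $f$ is odd, the duality between the Gauss--Manin systems of $f_t$ and $-f_t$, combined with $x\mapsto-x$, gives a $G_f$-invariant bilinear form. This completes the analogue of Theorem \ref{main}. For the potentials of Section 4 we have $M=\mathcal H/(\hbar-1)\mathcal H$, whose connection matrices lie in $\g$. Hence $\operatorname{Lie}G_f\subset\g$, and equality follows as before. Finally, the transcendence degree of the periods is $\dim G_f$.
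\end{proof}

\end{document}
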